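\documentclass[11pt,a4paper,abstract]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Non-planar second species solutions in the unrestricted three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spatial three-body problem with two small positive masses has non-planar solutions of Poincar\'e's second species, both periodic and chaotic.
They exist for every ratio of the two small masses and for every negative energy and nonzero angular momentum at which the limit problem has collisions with nonzero relative speed.
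The difficulty in space is a hidden symmetry: as a consequence of Lambert's theorem, closed chains of non-planar collision arcs can be slid along their line of nodes, and the known shadowing theorems do not apply to them.
We show that this symmetry is broken at order $\mu\log\mu$, where $\mu$ is the sum of the small masses, by the sum of the inverse relative speeds at the collisions.
This gives an explicit equation which a closed non-planar chain with proper deflections must satisfy in order to be a limit of periodic solutions.
If the collisions alternate between the two nodes, the equation is also sufficient under nondegeneracy conditions, and we construct chains which meet all of them.
\end{abstract}

\tableofcontents

\section{Introduction}

Two light planets revolving around a sun follow Kepler ellipses for as long as they keep away from each other.
In chapter~XXXII of~\cite{Poi99}, Poincar\'e proposed periodic solutions in which the planets nearly collide again and again, each encounter throwing them onto a new pair of ellipses.
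He called them solutions of the second species.
As the masses of the planets tend to zero, such a solution converges to a chain of Keplerian arcs joined at collisions, and the problem is to decide which chains arise in this way.
Poincar\'e sketched an argument but gave no proof.

Most rigorous results concern the restricted problem, where one planet has mass zero.
The planar circular case was treated by Marco and Niederman~\cite{MN95}, by Bolotin and MacKay~\cite{BM00} and recently by Guardia, Lamas and Seara~\cite{GLS25}, and the elliptic case by Bolotin~\cite{Bol05}.
Non-planar solutions of the circular restricted problem were found by Bolotin and MacKay in~\cite{BM06}.
For the unrestricted problem, which is the one Poincar\'e considered, Bolotin and Negrini~\cite{BN13a,BN13b} proved that nondegenerate chains in the plane are shadowed by solutions.
They found such chains when one planet is much lighter than the other and the heavier one moves on an almost circular orbit.
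Bolotin~\cite{Bol17} extended the shadowing theorems to space, still assuming that the chain is nondegenerate.
To our knowledge, no non-planar second species solution of the unrestricted problem has been constructed so far.
Our first result provides them.

\begin{theorem}\label{thm intro existence}
	For every ratio of the two small masses, the spatial three-body problem has non-planar periodic and chaotic solutions of the second species.
	They exist for every energy~$h$ and angular momentum~$G$ with $0<-2h|G|^2<1$.
\end{theorem}

This range is optimal.
For $G=0$ every motion of three bodies is planar, and for $-2h|G|^2\geq 1$ the limit problem has no collisions with nonzero relative speed.

We will see that the closed chains from which these solutions arise are degenerate: they come in one-parameter families with constant $h$ and~$G$.
Our second result says which members of such a family can survive.

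\begin{theorem}\label{thm intro selection}
	Consider a closed non-planar chain with collision points $x_0,\dots,x_{N-1}$, relative speeds $w_0,\dots,w_{N-1}$ at these points, and deflection angles different from $0$ and~$\pi$.
	If it is a limit of periodic solutions, then
	\begin{align}\label{eq selection}
		\sum_{n=0}^{N-1}\frac{|x_n|-|G|^2}{w_n^3\,|x_n|^4}\;x_n=0 .
	\end{align}
\end{theorem}

For example, if all collisions take place at the same point, then this point must lie at distance exactly $|G|^2$ from the sun.
The precise statements are theorems~\ref{thm main} and~\ref{thm necessary}.
Theorem~\ref{thm sufficient} is a converse of theorem~\ref{thm intro selection} for chains whose collisions alternate between the two sides of the sun.
We do not prove a converse for chains with two consecutive collisions at the same point.

Let us fix the setting.
The sun has mass~$1$ and the planets have masses $\mu\alpha_1$ and $\mu\alpha_2$, where $\alpha_1,\alpha_2>0$ and $\alpha_1+\alpha_2=1$.
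We abbreviate
\begin{align*}
	\alpha=\alpha_1\alpha_2,\qquad \beta=\alpha_2-\alpha_1,\qquad \eps=\mu|\log\mu| .
\end{align*}
In heliocentric positions $q_i\in\RR^3$ and scaled momenta $p_i$, the Hamiltonian and the angular momentum are
\begin{align*}
	H_\mu=\sum_{i=1}^2\left(\frac{|p_i|^2}{2\alpha_i}-\frac{\alpha_i}{|q_i|}\right)
	+\mu\left(\frac{|p_1+p_2|^2}{2}-\frac{\alpha}{|q_1-q_2|}\right),
	\qquad G=\sum_{i=1}^2q_i\times p_i .
\end{align*}
We write $\phi_\mu^t$ for the flow.
In the variables
\begin{align*}
	x=\alpha_1q_1+\alpha_2q_2,\qquad y=p_1+p_2,\qquad u=q_2-q_1,\qquad v=\frac{p_2}{\alpha_2}-\frac{p_1}{\alpha_1}
\end{align*}
the integrals become
\begin{align}\label{eq integrals}
	H_\mu=\frac{1+\mu}{2}|y|^2+\alpha\left(\frac{|v|^2}{2}-\frac{\mu}{|u|}\right)-\frac{\alpha_1}{|q_1|}-\frac{\alpha_2}{|q_2|},
	\qquad G=x\times y+\alpha\,u\times v,
\end{align}
and the equations of motion are
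\begin{align}\label{eq motion}
	\dot x=(1+\mu)y,\qquad \dot y=F_1(x,u),\qquad \dot u=v,\qquad \dot v=F_2(x,u)-\mu\frac{u}{|u|^3}.
\end{align}
Here $F_1$ and $F_2$ are analytic away from collisions with the sun, with $F_1(x,0)=-x/|x|^3$ and $F_2(x,0)=0$.
In particular the flow $\phi_0^t$, which consists of two uncoupled Kepler problems, is smooth across $u=0$.

After scaling and rotating we may assume $h=-1/2$ and $G=ce_3$, where $e_1,e_2,e_3$ is the standard basis.
The range in theorem~\ref{thm intro existence} is then $0<c<1$.
We set
\begin{align*}
	\M_\mu=\{H_\mu=-1/2,\ G=ce_3\}
\end{align*}
and denote by $R_\theta$ the rotation by the angle~$\theta$ about~$e_3$.
As usual in the three-body problem, a solution is called \emph{periodic} if it is periodic up to a rotation.
We will say explicitly when we mean periodicity in the inertial frame.

In section~\ref{section chains} we describe non-planar chains and their symmetry.
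Section~\ref{section near collisions} computes the effect of one near collision up to errors of order~$\mu$, which is just enough to see the term of order~$\eps$ that breaks the symmetry.
In section~\ref{section continuation} we derive from this the necessary and the sufficient conditions for a chain to be continued to $\mu>0$.
Chains satisfying the sufficient conditions are constructed in section~\ref{section sequences}, and section~\ref{section main proof} completes the proof.

\section{Collision chains}\label{section chains}

Consider a point of $\M_0$ with $u=0$.
By~\eqref{eq integrals} we have $x\times y=ce_3$.
Up to a rotation $R_\theta$ the point is therefore the \emph{collision state}
\begin{align*}
	Z(z,\omega):\qquad x=(r,0,0),\quad y=(P,c/r,0),\quad u=0,\quad v=w(z)\,\omega,
\end{align*}
where $z=(r,P)$, the vector $\omega$ has length one, and the relative speed $w=w(z)$ is given by
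\begin{align}\label{eq w}
	\alpha w^2=\frac2r-1-P^2-\frac{c^2}{r^2}.
\end{align}
The right-hand side is at most $c^{-2}-1$, so $w>0$ requires $c<1$.

\begin{definition}
	An \emph{arc} is a solution of $H_0$ in $\M_0$ on a compact time interval, with $u=0$ at the two ends and nowhere else, along which both planets move on non-rectilinear ellipses.
	It is \emph{non-planar} if the two ellipses lie in different planes.

	A \emph{non-planar chain} is a bi-infinite concatenation of non-planar arcs along which $x$ and~$y$ are continuous.
	Up to a common rotation, the states before and after its $n$-th collision are $Z(z_n,\omega_n^-)$ and $Z(z_n,\omega_n^+)$.
	We call $\lambda_n=(z_n,\omega_n^-,\omega_n^+)$ the \emph{data} of the collision.
	They are \emph{admissible} if $\omega_n^+\neq\pm\omega_n^-$, and the chain is admissible if all its collisions are.
\end{definition}

\begin{definition}
	A chain is \emph{$N$-periodic} if the shift by $N$ arcs acts on it as a rotation~$R_\theta$, and \emph{closed} if this rotation is the identity.
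	An $N$-periodic chain is \emph{generating} if, for a sequence $\mu\to0$, there are collision-free periodic solutions of $H_\mu$ whose periods converge to the duration of $N$ arcs, whose integrals converge to those of the chain, and whose positions converge to those of the chain uniformly on bounded time intervals.
\end{definition}

\subsection{Non-planar arcs}

The two planes of a non-planar arc meet in a line through the sun, the \emph{line of nodes}, and both collisions lie on it.
So the two collision points either coincide or lie on opposite sides of the sun.
In the second case we call the arc \emph{nodal}.
Such arcs were used for the restricted problem in~\cite{BM06}.
All collisions of a non-planar chain lie on one line, and so a periodic chain becomes closed after doubling its period if necessary.

The following is a special case of Lambert's theorem, for which we refer to~\cite{Alb19}.
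The point is that the radii $r$ and $r'$ enter the energy and the time only through their sum.

\begin{lemma}\label{lemma Lambert}
	Let a Kepler ellipse pass through $(r,0,0)$ at time zero with radial velocity~$\rho$ and angular momentum of modulus $\sqrt{\ell}>0$.
	Let $r'$ be the distance at which it crosses the opposite half-line, and put $s=r+r'$.
	Then the radial velocity at this crossing is $-\rho$.
	The number $\ell$ and the semi-major axis $a$ satisfy
	\begin{align*}
		\ell=\frac{2rr'}{s},\qquad \frac1a=\frac2s-\rho^2,
	\end{align*}
	and the crossing takes place at the times
	\begin{align*}
		\tau_k(s,\rho)=a^{3/2}\left((2k+1)\pi+2\arctan(\rho\sqrt a)\right)+as\rho,\qquad k=0,1,2,\dots
	\end{align*}
\end{lemma}

\begin{proof}
	In terms of the polar angle $\varphi$ the ellipse is
	\begin{align*}
		\frac1{|q|}=\frac1\ell+\left(\frac1r-\frac1\ell\right)\cos\varphi-\frac{\rho}{\sqrt\ell}\sin\varphi ,
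	\end{align*}
	and the radial velocity is $-\sqrt\ell\,\partial_\varphi|q|^{-1}$.
	Putting $\varphi=\pi$ gives the radial velocity and the formula for~$\ell$.
	The energy is then $\rho^2/2+\ell/(2r^2)-1/r=\rho^2/2-1/s$.

	If $\Delta$ is the increment of the eccentric anomaly, Lagrange's classical formulae read $q(t)=fq(0)+g\dot q(0)$ with
	\begin{align*}
		f=1-\frac ar(1-\cos\Delta),\qquad
		g=t-a^{3/2}(\Delta-\sin\Delta)=r\sqrt a\sin\Delta+ar\rho(1-\cos\Delta).
	\end{align*}
	At the crossing we have $f=-r'/r$ and $g=0$.
	Hence $a(1-\cos\Delta)=s$, $\sqrt a\sin\Delta=-s\rho$ and $t=a^{3/2}(\Delta-\sin\Delta)$.
	The first two equations give $\cot(\Delta/2)=-\rho\sqrt a$, and the formula for $\tau_k$ follows.
\end{proof}

Now take a nodal arc starting at $Z(z,\omega)$.
The two planets have the same $r$ and $r'$, and hence the same $s$ and~$\ell$.
Their initial radial velocities satisfy $\alpha_1\rho_1+\alpha_2\rho_2=P$, so we can write
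\begin{align*}
	\rho_1=P+\alpha_2\nu,\qquad \rho_2=P-\alpha_1\nu,\qquad\text{where } \nu=-v\cdot e_1 .
\end{align*}
By the lemma, the equation $H_0=-1/2$ is equivalent to
\begin{align}\label{eq s}
	s=\frac{2}{1+P^2+\alpha\nu^2},
\end{align}
and the semi-major axes are given by
\begin{align}\label{eq axes}
	\frac1{a_1}=1-\alpha_2Q,\qquad \frac1{a_2}=1+\alpha_1Q,\qquad Q=2P\nu+\beta\nu^2 .
\end{align}
Both numbers must be positive.
If the planets make $k=(k_1,k_2)$ full revolutions, they arrive simultaneously if and only if
\begin{align}\label{eq timing}
	\Theta_k(P,\nu):=\tau_{k_1}(s,\rho_1)-\tau_{k_2}(s,\rho_2)=0,
\end{align}
where $s$ is given by~\eqref{eq s}.
Finally, the components $v_1^\perp,v_2^\perp$ of the initial velocities perpendicular to~$e_1$ both have length $\sqrt\ell/r$, and they satisfy $\alpha_1v_1^\perp+\alpha_2v_2^\perp=(c/r)e_2$.
This triangle can be formed with linearly independent sides if and only if
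\begin{align}\label{eq triangle}
	\beta^2\ell<c^2<\ell,\qquad\text{where } \ell=\frac{2r(s-r)}{s}.
\end{align}
There are then exactly two solutions, which are mirror images in the plane~$e_3^\perp$.
We distinguish them by the \emph{sign} $\sigma=\operatorname{sign}(v\cdot e_3)$ of the arc.
It tells which planet leaves the collision upwards.

Conversely, let $r,P,\nu,k$ satisfy \eqref{eq timing} and~\eqref{eq triangle} with $a_1,a_2>0$, and choose a sign.
Reading the computation backwards, we get a non-planar solution in $\M_0$ from a collision at $(r,0,0)$ to a collision at $(r-s,0,0)$.
It is a nodal arc unless the planets collide earlier.

\subsection{The hidden symmetry}

We call a nodal arc \emph{regular} if $\partial_\nu\Theta_k\neq0$.
Then \eqref{eq timing} and~\eqref{eq s} determine $\nu$ and $s$ locally as functions of~$P$.
These functions depend neither on~$r$, nor on~$c$, nor on the sign.
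Every nearby $z$ is the start of a nearby nodal arc, which ends in a state $R_\pi Z(f(z),\omega')$ with
\begin{align}\label{eq arc map}
	f(r,P)=(s(P)-r,\,-P).
\end{align}
A chain of regular nodal arcs will be called a \emph{regular nodal chain}.
Its data satisfy $r_n+r_{n+1}=s_n(P_n)$ and $P_{n+1}=-P_n$, and an $N$-periodic one is closed if and only if $N$ is even.

These relations are preserved by the substitution $r_n\mapsto r_n+(-1)^n\xi$, which translates all collision points along the line of nodes.
So every closed regular nodal chain belongs to a one-parameter family of closed chains with the same energy, angular momentum and period.
In particular it is degenerate in the sense of~\cite{Bol17}.
The integral that belongs to this symmetry is $(-1)^nP_n$, the component of $y$ along the line of nodes.

The fate of the family will be decided by the function
\begin{align}\label{eq V}
	V(z)=\frac{\alpha}{w(z)},\qquad\text{with derivatives}\qquad V_r=\frac{r-c^2}{r^3w^3},\qquad V_P=\frac{P}{w^3}.
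\end{align}
For a closed regular nodal chain of period $N$ we define its \emph{potential} and its \emph{twist} by
\begin{align}\label{eq W and D}
	W(\xi)=\sum_{n=0}^{N-1}V\bigl(r_n+(-1)^n\xi,\,P_n\bigr),\qquad D=\sum_{n=0}^{N-1}s_n'(P_n).
\end{align}
Replacing some of the arcs by their mirror images changes none of the points~$z_n$.
So the chain can be given any sequence of signs $\sigma\in\{\pm1\}^\ZZ$, periodic or not.

\section{Near collisions}\label{section near collisions}

During a near collision the relative position $u$ follows a Kepler hyperbola of size~$\mu$.
Motion on a hyperbola differs from uniform motion by a logarithmic term.
The resulting shift of time by order $\mu\log\mu$ is familiar from the matched asymptotic expansions of Breakwell and Perko~\cite{BP66}, and errors of this order appear in the shadowing theorems of~\cite{BN13b,Bol17}.
We need its exact coefficient, with a remainder that is small together with its first derivatives.

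We write $g=O_1(m)$ if $g$ and its first derivatives with respect to the parameters are bounded by~$Cm$, where $C$ does not depend on $\mu$ or on time.
In this section the parameters are $\lambda=(z,\omega^-,\omega^+)$, and they range over a small neighbourhood of given admissible data.
Here and in section~\ref{section continuation}, all estimates are locally uniform in~$c$.

\subsection{Pericentre states}

For $w>0$ and $\omega^+\neq\pm\omega^-$ there is exactly one solution $U(\tau)$ of $U''=-U/|U|^3$ that has its pericentre at $\tau=0$ and satisfies $U'(\pm\infty)=w\omega^\pm$.
It depends analytically on $w$ and~$\omega^\pm$.
We look for a point of $\M_\mu$ of the form
\begin{align*}
	x=(r,0,x_3),\qquad y=(P,y_2,y_3),\qquad u=\mu U(0),\qquad v=U'(0).
\end{align*}
At such a point $|v|^2/2-\mu/|u|=w^2/2$ and $x\times y=(-x_3y_2,\ x_3P-ry_3,\ ry_2)$.
By~\eqref{eq integrals}, the four equations for $(x_3,y_2,y_3,w)$ are analytic in~$\mu$ near zero.
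For $\mu=0$ they have the solution $(0,c/r,0,w(z))$, at which their Jacobian is invertible because $c>0$ and $w(z)>0$.
The implicit function theorem gives a locally unique solution, which differs from this one by~$O_1(\mu)$.
We call the resulting point the \emph{pericentre state} $Y_\mu(\lambda)\in\M_\mu$.
The same Jacobian shows that $H_0$ and the three components of $G$ are independent at the collision states, and hence along all arcs.

\begin{lemma}\label{lemma passage}
	With $w=w(z)$, put
	\begin{align*}
		X=(-V_P,\,V_r),\qquad \delta=\frac{\eps}{w^3},\qquad \theta=-\frac{\eps c}{r^2w^3}.
	\end{align*}
	For every sufficiently small $t_0>0$ we have, as $\mu\to0$,
	\begin{align*}
		\phi_\mu^{\pm t_0}Y_\mu(\lambda)=\phi_0^{\pm(t_0+\delta)}R_{\pm\theta}\,Z\bigl(z\pm\eps X(z),\,R_{\mp\theta}\,\omega^\pm\bigr)+O_1(\mu).
	\end{align*}
	Moreover, $|u(t)|/(|t|+\mu)$ stays between two positive constants for $|t|\leq t_0$.
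\end{lemma}

\begin{proof}
	We treat positive times and write $\omega=\omega^+$.
	Negative times are handled in the same way, with $\omega^-$ in place of $\omega^+$ and $-\delta$ in place of~$\delta$.

	\emph{The hyperbola.}
	Let $\kappa>1$ be the eccentricity of $U$, let $b$ be the direction of its pericentre, and let $F$ be the hyperbolic anomaly.
	The standard parametrisation can be written as
	\begin{gather*}
		w^3\tau=\kappa\sinh F-F,\qquad w^2|U|=\kappa\cosh F-1,\\
		U=w\tau\,\omega+w^{-2}F\,\omega+w^{-2}(\kappa-e^{-F})\,b .
	\end{gather*}
	For $\tau\geq0$ the first equation gives $F=\log(1+\tau)+O_1(1)$ and $F'=O_1(1/(1+\tau))$.
	Put $u_K(t)=\mu U(t/\mu)$ and $\bar u(t)=w(z)(t+\delta)\omega$.
	The asymptotic speed of $U$ is $w(z)+O_1(\mu)$, and $\log(1+t/\mu)=|\log\mu|+\log(t+\mu)$.
	For $t\geq 0$ and $t+\mu\leq1/2$ we thus obtain
	\begin{equation}\label{eq hyperbola}
	\begin{gathered}
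		|u_K|\geq (t+\mu)/C,\qquad u_K=O_1(t+\mu),\\
		u_K-\bar u=O_1\bigl(\mu|\log(t+\mu)|\bigr),\qquad \dot u_K-\dot{\bar u}=O_1\bigl(\mu/(t+\mu)\bigr).
	\end{gathered}
	\end{equation}

	\emph{The deviation from the hyperbola.}
	Write $u=u_K+\eta$.
	Then $\eta(0)=\dot\eta(0)=0$ and
	\begin{align*}
		\ddot\eta=F_2(x,u)-J,\qquad J=\mu\left(\frac{u}{|u|^3}-\frac{u_K}{|u_K|^3}\right).
	\end{align*}
	As long as $|\eta|\leq|u_K|/2$ and $(x,y)$ stays near its initial value, the identity $F_2(x,0)=0$ gives
	\begin{align*}
		|\ddot\eta|\leq C(t+\mu)+\frac{C\mu|\eta|}{(t+\mu)^3}.
	\end{align*}
	We have $|\eta(t)|\leq t\max_{[0,t]}|\dot\eta|$ and $\int_0^\infty\mu(t+\mu)^{-2}\,dt=1$.
	Gronwall's inequality, applied to $\max_{[0,t]}|\dot\eta|$, therefore yields $|\dot\eta|\leq C(t+\mu)^2$ and $|\eta|\leq C(t+\mu)^3$.
	If $t_0$ and $\mu$ are small, the two provisional assumptions consequently hold on all of $[0,t_0]$.
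	This proves the last claim of the lemma.

	Let $\partial$ be the derivative with respect to one of the parameters.
	Since $\partial_xF_2=O(|u|)$, the variational equations give
	\begin{align*}
		|\partial(\dot x,\dot y)|&\leq C\bigl(1+|\partial(x,y)|+|\partial\eta|\bigr),\\
		|\partial\ddot\eta|&\leq C(t+\mu)\bigl(1+|\partial(x,y)|\bigr)+C|\partial\eta|+\frac{C\mu(|\eta|+|\partial\eta|)}{(t+\mu)^3}.
	\end{align*}
	The same use of Gronwall's inequality shows first that $\partial(x,y)$ and $\partial\dot\eta$ are bounded, and then, by the second line alone, that $|\partial\eta|\leq C(t+\mu)^3$.
	Thus $(x,y)=O_1(1)$ and $\eta=O_1((t+\mu)^3)$, and so $J=O_1(\mu)$.

	\emph{Comparison with the limit problem.}
	By these estimates and~\eqref{eq hyperbola}, the functions $x,y,\eta$ solve
	\begin{align*}
		\dot x=y,\qquad \dot y=F_1(x,\bar u+\eta),\qquad \ddot\eta=F_2(x,\bar u+\eta)
	\end{align*}
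	up to errors $O_1(\mu|\log(t+\mu)|)$, whose integrals over $[0,t_0]$ are~$O_1(\mu)$.
	Without the errors, this is the smooth system $H_0$ for the relative position $\bar u+\eta$.
	We apply Gronwall's inequality to it and to its variational equation, and use~\eqref{eq hyperbola} once more at $t=t_0$.
	With $x_0=(r,0,0)$ and $y_0=(P,c/r,0)$ the result is
	\begin{align*}
		\phi_\mu^{t_0}Y_\mu(\lambda)=\phi_0^{t_0}\bigl(x_0,\,y_0,\,\delta w\omega,\,w\omega\bigr)+O_1(\mu).
	\end{align*}
	By Taylor's formula,
	\begin{align*}
		\bigl(x_0,\,y_0,\,\delta w\omega,\,w\omega\bigr)=\phi_0^\delta\bigl(x_0-\delta y_0,\ y_0+\delta x_0/r^3,\ 0,\ w\omega\bigr)+O_1(\eps^2).
	\end{align*}
	Up to errors $O_1(\eps^2)$, the state on the right lies in~$\M_0$, has polar angle $-\delta c/r^2=\theta$, and has radius $r-\delta P$ and radial momentum $P+\delta(r^{-2}-c^2r^{-3})$.
	By~\eqref{eq V}, the last two numbers are the components of $z+\eps X(z)$.
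	Since $\eps^2=o(\mu)$, the lemma follows.
\end{proof}

So a near collision acts like a collision of the limit problem, except that $z$ is displaced by $2\eps X(z)$.
For the necessary condition we also have to know that every solution close to an admissible collision is of the kind just described.

\begin{lemma}\label{lemma converse}
	For a sequence $\mu\to0$, let $\gamma_\mu$ be collision-free solutions with energy $-1/2$ and angular momenta $c_\mu e_3\to ce_3$.
	Suppose that near $t=0$ their positions converge uniformly to those of a chain which at $t=0$ passes from $Z(z,\omega^-)$ to $Z(z,\omega^+)$, with admissible data~$\lambda$.
	Then $\gamma_\mu(t_\mu)=R_{\theta_\mu}Y_\mu(\lambda_\mu)$ for some $t_\mu\to0$, $\theta_\mu\to0$ and $\lambda_\mu\to\lambda$.
\end{lemma}

\begin{proof}
	We work on a small fixed interval around $t=0$.
	Since $\ddot x$ is bounded, $y$ converges uniformly.
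	In the same way $v$ converges locally uniformly away from $t=0$.
	Let $|u|$ attain its minimum $d$ at the time~$t_\mu$, so that $d\to0$ and $t_\mu\to0$.
	By~\eqref{eq integrals}, the quantity $|v|^2-2\mu/|u|$ is close to $w^2$ on the whole interval, and at $t_\mu$ it converges to~$w^2$.
	Hence
	\begin{align*}
		\frac{d}{dt}(u\cdot v)=|v|^2-\frac{\mu}{|u|}+u\cdot F_2\geq\frac{w^2}{2}.
	\end{align*}
	So $u\cdot v$ has the sign of $t-t_\mu$, and $|u|\geq(d+|t-t_\mu|)/C$.
	Integrating~\eqref{eq motion}, we get for $0\leq T\leq t_1$
	\begin{align}\label{eq tail}
		|v(t_\mu\pm t_1)-v(t_\mu\pm T)|\leq\frac{C\mu}{d+T}+Ct_1 .
	\end{align}
	Suppose $d/\mu\to\infty$ along a subsequence.
	Taking $T=0$ and letting first $\mu$ and then $t_1$ tend to zero, we find $\omega^+=\omega^-$, which is excluded.
	So $d=O(\mu)$.

	Consider the scaled angular momentum and the Laplace vector,
	\begin{align*}
		L=\frac{u\times v}{\mu},\qquad A=v\times L-\frac{u}{|u|}.
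	\end{align*}
	At the time $t_\mu$ we have $|L|^2=(d/\mu)^2(w^2+o(1))+2d/\mu$ and $|A|^2=1+(w^2+o(1))|L|^2$.
	So both vectors are bounded there; let $L_0$ and $A_0$ be their limits along a subsequence.
	Their time derivatives come only from $F_2$ and are $O(|u|^2(1+|v|)/\mu)$.
	For fixed $K$ we have $|u|=O(\mu)$ and $|v|^2=O(1+\mu/|u|)$ on the interval $|t-t_\mu|\leq K\mu$, so that $L\to L_0$ and $A\to A_0$ on it.
	At its two ends, \eqref{eq tail} gives $v=w\omega^\pm+O(1/K)+o(1)$.
	There we also have $|u\times v|/|u|=\mu|L|/|u|=O(1/K)$, and therefore $u/|u|=\pm\omega^\pm+O(1/K)+o(1)$.
	Letting $\mu\to0$ and then $K\to\infty$ yields
	\begin{align}\label{eq Laplace}
		A_0=w\,\omega^\pm\times L_0\mp\omega^\pm .
	\end{align}
	If $L_0=0$, then $\omega^+=-\omega^-$, which is again excluded.
	So the Kepler orbits with pericentre state $(u(t_\mu)/\mu,v(t_\mu))$ converge to the non-rectilinear hyperbola with integrals $w$, $L_0$ and~$A_0$.
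	Its asymptotic directions also solve the linear equations~\eqref{eq Laplace}, whose solutions are unique.
	Hence they are $\omega^\pm$, whichever subsequence was chosen.
	Finally we rotate so that $x(t_\mu)\cdot e_2=0$, and the claim follows from the local uniqueness of the pericentre state.
\end{proof}

\section{Continuation of chains}\label{section continuation}

\subsection{A necessary condition}

We can now prove theorem~\ref{thm intro selection}.
The arcs are not assumed to be nodal or regular.

\begin{theorem}\label{thm necessary}
	Every closed admissible non-planar chain which is generating satisfies~\eqref{eq selection}.
\end{theorem}

\begin{proof}
	After scalings and rotations that tend to the identity, we may assume that the approximating solutions have energy $-1/2$ and angular momenta~$c_\mu e_3$.
	By lemma~\ref{lemma converse} they pass through rotated pericentre states whose data converge to those of the chain.
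	We denote the first components of these data by $z_n^\mu=(r_n^\mu,P_n^\mu)$, and by periodicity we can take $z_N^\mu=z_0^\mu$.

	Between two near collisions $\phi_\mu$ is a regular perturbation of~$\phi_0$.
	By lemma~\ref{lemma passage} there is therefore an orbit of $H_0$, close to the $n$-th arc, which starts in a collision state with parameter $z_n^\mu+\eps X(z_n^\mu)$ and ends at distance $O(\mu)$ from a collision state with parameter $z_{n+1}^\mu-\eps X(z_{n+1}^\mu)$.
	Along this orbit the planets move in two fixed planes, whose angle is bounded away from $0$ and~$\pi$.
	At the end they are $O(\mu)$-close to each other, and hence to the line in which the planes meet.
	As they cross this line transversally, the state of each planet is $O(\mu)$-close to its state at a crossing.
	There its radial velocity is the initial one if the crossing is on the initial side of the sun, and by lemma~\ref{lemma Lambert} it is the opposite one otherwise.

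	Write the collision points of the chain as $x_n=\iota_nr_ne_1$ with $\iota_n=\pm1$.
	We have shown that
	\begin{align*}
		\iota_{n+1}\bigl(P_{n+1}^\mu-\eps V_r(z_{n+1}^\mu)\bigr)=\iota_n\bigl(P_n^\mu+\eps V_r(z_n^\mu)\bigr)+O(\mu).
	\end{align*}
	Since $\iota_N=\iota_0$, summing over a period gives $2\eps\sum_n\iota_nV_r(z_n^\mu)=O(\mu)$.
	Now $\mu/\eps\to0$, so $\sum_n\iota_nV_r(z_n)=0$.
	By~\eqref{eq V}, this is~\eqref{eq selection}.
\end{proof}

For a regular nodal chain, the condition says that $W'(0)=0$.

\subsection{A sufficient condition}

We first join two pericentre states along one arc.

\begin{lemma}\label{lemma matching}
	Let a regular nodal arc of duration $T_*$, with map $f$ as in~\eqref{eq arc map}, join two collisions with admissible data $\lambda_*$ and~$\lambda_*'$.
	Put $K=\mathrm{id}+\eps X$.
	For small $\mu$ and for $(\lambda,\lambda',T,\vartheta)$ in a fixed neighbourhood of $(\lambda_*,\lambda_*',T_*,\pi)$, the equation
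	\begin{align}\label{eq connection}
		\phi_\mu^TY_\mu(\lambda)=R_\vartheta Y_\mu(\lambda')
	\end{align}
	is equivalent to a system of the form
	\begin{align}
		z'&=K\circ f\circ K(z)+O_1(\mu),\label{eq z step}\\
		(\omega^+,\omega'^-,T)&=E(z)+O_1(\eps),\label{eq omega step}\\
		\vartheta&=\pi+\theta(z)+\theta(f(z))+O_1(\mu).\label{eq angle step}
	\end{align}
	Here $E$ is smooth and independent of~$\mu$, the angle $\theta$ is that of lemma~\ref{lemma passage}, and the remainders are functions of $(z,\omega^-,\omega'^+)$.
\end{lemma}

\begin{proof}
	We apply $\phi_\mu^{-t_0}$ to both sides of~\eqref{eq connection}.
	This gives two points of $\M_\mu$ near a fixed interior point of the arc.
	Choose a map $\Gamma$ to $\RR^8$ such that $(\Gamma,H_0,G)$ are coordinates near that point.
	For small $\mu$, the functions $(\Gamma,H_\mu,G)$ are coordinates on a fixed neighbourhood, so the two points agree if and only if their images under $\Gamma$ do.
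	By lemma~\ref{lemma passage}, this equation has the form $\mathcal F_\eps+O_1(\mu)=0$, where
	\begin{align*}
		\mathcal F_\eps={}&\Gamma\Bigl(\phi_0^{T-t_0+\delta}R_\theta Z\bigl(z+\eps X(z),R_{-\theta}\,\omega^+\bigr)\Bigr)\\
		&-\Gamma\Bigl(\phi_0^{-t_0-\delta'}R_{\vartheta-\theta'}Z\bigl(z'-\eps X(z'),R_{\theta'}\,\omega'^-\bigr)\Bigr)
	\end{align*}
	and $\delta',\theta'$ belong to~$z'$.
	The map $\mathcal F_\eps$ is smooth in all its variables, including~$\eps$.
	We solve for the eight unknowns $(\omega^+,T,z',\omega'^-,\vartheta)$.

	We claim that the derivative of $\mathcal F_0$ with respect to these unknowns is invertible.
	Take a vector in its kernel, and mark the corresponding first variations by a hat.
	As $\Gamma$ is a chart of $\M_0$, the states $\phi_0^TZ(z,\omega^+)$ and $R_\vartheta Z(z',\omega'^-)$ have the same variation.
	In particular $\hat q_1=\hat q_2$ at the end of the arc.
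	For every $\omega^+$ near the given one, planet~$i$ crosses the half-line opposite to $e_1$ at some distance $r_i'$ at the time $T_i=\tau_{k_i}(r+r_i',\rho_i)$.
	At the end of the arc we therefore have
	\begin{align*}
		\hat q_i=-\hat r_i'\,e_1+(\hat T-\hat T_i)\,\dot q_i .
	\end{align*}
	The vectors $e_1,\dot q_1,\dot q_2$ are linearly independent because the arc is non-planar.
	So $\hat r_1'=\hat r_2'$ and $\hat T_1=\hat T_2=\hat T$.
	Hence the linearisations of \eqref{eq s} and~\eqref{eq timing} hold, with $\hat P=0$ and $\hat s=\hat r_i'$.
	By regularity $\hat\nu=0$, and then $\hat s=0$ and $\hat T=0$.
	The initial velocities of the planets vary by $-\alpha_2\hat v$ and $\alpha_1\hat v$, where $\hat v=w\hat\omega^+$.
	From $\hat\nu=0$ we get $\hat v\cdot e_1=0$.
	From $\hat r_i'=0$ and lemma~\ref{lemma Lambert} we see that the lengths $|v_i^\perp|$ do not vary, so $\hat v\cdot v_1^\perp=\hat v\cdot v_2^\perp=0$.
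	Thus $\hat\omega^+=0$.
	The remaining variations vanish because $(\vartheta,z',\omega'^-)\mapsto R_\vartheta Z(z',\omega'^-)$ is an immersion.
	This proves the claim.

	By the implicit function theorem, $\mathcal F_\eps=0$ has a locally unique solution, which is smooth in $(z,\eps)$.
	It is given by the nodal arc which starts with the parameter $z+\eps X(z)$.
	So it satisfies
	\begin{align*}
		z'-\eps X(z')=f\bigl(z+\eps X(z)\bigr),\qquad \vartheta=\pi+\theta+\theta' .
	\end{align*}
	Adding a term $O_1(\mu)$ to the equation changes the solution by~$O_1(\mu)$.
	Since $\eps^2=o(\mu)$, this gives \eqref{eq z step}--\eqref{eq angle step}.
\end{proof}

We say that solutions $\gamma_\mu$ in $\M_\mu$ \emph{shadow} a chain if they consist of consecutive pieces as in~\eqref{eq connection} whose data differ from those of the chain by $O(1/|\log\mu|)$, uniformly in~$n$.
Such solutions are defined for all time.
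They have no collisions, and the least distance between the planets at each encounter lies between $\mu/C$ and~$C\mu$.
Up to a shift of time and a rotation, the positions along the $n$-th piece converge to those along the $n$-th arc.

\begin{theorem}\label{thm sufficient}
	Consider an $N$-periodic admissible regular nodal chain.
	\begin{enumerate}[(i)]
		\item If $N$ is odd, the chain is generating.
		\item If $N$ is even, $W'(0)=0$ and $D\,W''(0)\neq0$, the chain is generating.
		\item If $N$ is even, $W'(0)=0$ and $D\,W''(0)<0$, then there is $\mu_0>0$ with the following property.
		For $0<\mu<\mu_0$ and every sequence of signs $\sigma$ for which the chain is admissible, the chain with these signs is shadowed by a solution $\gamma_{\mu,\sigma}$.
		Its data depend continuously on $\sigma$ in the product topology, and it is periodic if $\sigma$ is.
	\end{enumerate}
\end{theorem}

\begin{proof}
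	We have to solve \eqref{eq z step} and~\eqref{eq omega step} along all arcs at once.
	The times $T$ and the angles~$\vartheta$ are then determined.
	In this proof the data of the chain carry a star.

	\emph{Reduction to blocks.}
	Consider the block of arcs $jN,\dots,(j+1)N-1$, and regard $z_{jN}$, $\omega^-_{jN}$ and $\omega^+_{(j+1)N}$ as given.
	Without the remainders, the equations of the block determine all its other variables recursively from~$z_{jN}$.
	By the implicit function theorem they can also be solved with the remainders, and the solution is $O_1(1)$ as a function of the given variables.
	So the remainders keep their orders when we substitute it.
	Using charts on the sphere, let $d_j$ be the difference between $(\omega^+_{jN},\omega^-_{(j+1)N})$ and the value which the recursion for $\mu=0$ assigns to~$z_{jN}$.
	We are left with the equations
	\begin{align}\label{eq block}
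		z_{(j+1)N}=g_\eps(z_{jN})+O_1(\mu),\qquad d_j=O_1(\eps),
	\end{align}
	where $g_\eps=(Kf_{N-1}K)\circ\dots\circ(Kf_0K)$.
	The remainders are functions of $(z_{iN},d_i)$ with $|i-j|\leq1$.
	They depend on $\sigma$ only through the $N+2$ signs in and next to the block, so all estimates are uniform in $j$ and~$\sigma$.

	\emph{Odd period.}
	If $N$ is odd, then by~\eqref{eq arc map} the derivative of $g_0$ at its fixed point $z_0^*$ has the double eigenvalue~$-1$.
	The implicit function theorem gives a constant solution of~\eqref{eq block} that converges to $(z_0^*,0)$, and this proves~(i).

	\emph{Even period.}
	Let $N$ be even.
	For $z=(r,P)$, let $\bar z_0=z,\bar z_1,\dots,\bar z_N$ be its orbit under the maps~$f_n$.
	These maps preserve $(-1)^nP_n$, and so
	\begin{align*}
		g_\eps(r,P)=\bigl(r-A(P)+O_1(\eps),\ \ P+2\eps S(r,P)+O_1(\eps^2)\bigr),
	\end{align*}
	where
	\begin{align}
		A(P)&=\sum_{n=0}^{N-1}(-1)^ns_n\bigl((-1)^nP\bigr),\label{eq A}\\
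		S(z)&=\frac{V_r(\bar z_0)+V_r(\bar z_N)}{2}+\sum_{n=1}^{N-1}(-1)^nV_r(\bar z_n).\notag
	\end{align}
	By~\eqref{eq W and D} we have $A(P_0^*)=0$, $A'(P_0^*)=D$ and $S(r_0^*+\xi,P_0^*)=W'(\xi)$.
	We substitute
	\begin{align*}
		z_{jN}=\bigl(r_0^*+\xi_j,\ P_0^*+\sqrt\eps\,\Pi_j\bigr),\qquad \zeta_j=(\xi_j,\Pi_j),
	\end{align*}
	and put $B=W''(0)$.
	Since $\mu/\eps=1/|\log\mu|$, the first equation in~\eqref{eq block} becomes
	\begin{align}\label{eq scaled}
		\frac{\zeta_{j+1}-\zeta_j}{\sqrt\eps}-M\zeta_j=\begin{pmatrix}0\\2W'(\xi_j)-2B\xi_j\end{pmatrix}+O_1\!\left(\frac1{|\log\mu|}\right),
		\qquad M=\begin{pmatrix}0&-D\\2B&0\end{pmatrix},
	\end{align}
	where derivatives are now taken with respect to the variables $\zeta_i$ and~$d_i$.

	Denote the left-hand side by $(\Lambda\zeta)_j$.
	In case~(ii) we restrict to constant sequences, on which $\Lambda=-M$ is invertible.
	In case~(iii) we work in the space of bounded sequences.
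	Here $M$ has real eigenvalues $\pm m$ with $m=\sqrt{-2DB}$.
	In an eigenbasis, the equation $\Lambda\zeta=\varphi$ splits into the scalar equations $\zeta^\pm_{j+1}=(1\pm m\sqrt\eps)\zeta^\pm_j+\sqrt\eps\,\varphi^\pm_j$.
	Summing a geometric series shows that each has exactly one bounded solution, of norm at most $\|\varphi^\pm\|_\infty/m$.
	So in both cases $\Lambda^{-1}$ is bounded independently of~$\mu$.

	Applying $\Lambda^{-1}$ to~\eqref{eq scaled} turns the system into a fixed point problem for $(\zeta,d)$.
	On the ball of radius $\varrho$ in the supremum norm, the map in question has Lipschitz constant $O(\varrho+1/|\log\mu|)$.
	Because $W'(0)=0$, it moves the origin by $O(1/|\log\mu|)$.
	For a small fixed $\varrho$ and all small $\mu$ it is therefore a contraction of the ball into itself, and its unique fixed point has norm $O(1/|\log\mu|)$.
	This proves~(ii) and the existence in~(iii).

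	By uniqueness, shifting $\sigma$ by $N$ places shifts the fixed point by one place.
	So periodic sequences give periodic solutions.
	Finally, let sequences of signs converge to~$\sigma$.
	The ball is compact in the product topology, and each equation involves only finitely many variables and signs.
	Hence every limit of the corresponding fixed points is a fixed point for~$\sigma$, and continuity follows from uniqueness.
\end{proof}

\section{Sequences of chains}\label{section sequences}

It remains to find chains to which part~(iii) applies.
As in~\cite{Bol05}, we let the numbers of revolutions tend to infinity.
In this limit the timing condition~\eqref{eq timing} only fixes the ratio of the two periods, and the twist can be computed explicitly.

\begin{lemma}\label{lemma many revolutions}
	Let $(\bar P,\bar\nu)$ satisfy $a_1,a_2>0$ and $\bar P+\beta\bar\nu\neq0$.
	Let $k_1\to\infty$, and let $k_2/k_1$ converge to the value of $(a_1/a_2)^{3/2}$ at $(\bar P,\bar\nu)$.
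	Then for large $k_1$ we have $\partial_\nu\Theta_k\neq0$ on a fixed neighbourhood of $(\bar P,\bar\nu)$.
	In this neighbourhood the set $\{\Theta_k=0\}$ is a graph over $P$ which converges in $C^1$ to the level curve of $Q$ through $(\bar P,\bar\nu)$.
	Along this level curve, $ds/dP$ is equal to
	\begin{align}\label{eq psi}
		\psi(P,\nu)=-s^2\left(P-\frac{\alpha\nu^2}{P+\beta\nu}\right).
	\end{align}
\end{lemma}

\begin{proof}
	By lemma~\ref{lemma Lambert} we have, in the $C^1$ sense,
	\begin{align}\label{eq large k}
		\frac{\Theta_k}{2\pi k_1a_2^{3/2}}=\left(\frac{a_1}{a_2}\right)^{3/2}-\frac{k_2}{k_1}+O\!\left(\frac1{k_1}\right).
	\end{align}
	By~\eqref{eq axes}, the ratio $a_1/a_2$ is a function of $Q$ with positive derivative, and $\partial_\nu Q=2(P+\beta\nu)\neq0$.
	The first two claims now follow from the implicit function theorem.
	On a level curve of $Q$ we have $d\nu/dP=-\nu/(P+\beta\nu)$, and differentiating~\eqref{eq s} gives~\eqref{eq psi}.
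\end{proof}

\begin{lemma}\label{lemma construction}
	For all $\alpha_1,\alpha_2$ and every $c\in(0,1)$ there is a closed regular nodal chain of period four with
	\begin{align*}
		W'(0)=0,\qquad W''(0)>0,\qquad D<0,
	\end{align*}
	which is admissible for every sequence of signs.
\end{lemma}

\begin{proof}
	We first choose limit data which satisfy everything except the timing condition.

	\emph{The limit data.}
	Since $c<1$ and $\beta^2<1$, there is $\bar r\in(0,1)$ with $\beta^2\bar r<c^2<\bar r$.
	Define $\bar P>0$ by $1+\bar P^2=1/\bar r$.
	Then~\eqref{eq triangle} holds whenever $r$ and $s-r$ are close to~$\bar r$.
	Let $m(r)$ be the right-hand side of~\eqref{eq w} for $P=\pm\bar P$, and put $\kappa=c^2/\bar r<1$.
	At $r=\bar r$ we have
	\begin{align*}
		m=\frac{1-\kappa}{\bar r},\qquad m'=-\frac{2(1-\kappa)}{\bar r^2},\qquad m''=\frac{4-6\kappa}{\bar r^3},\qquad
		3m'^2-2mm''=\frac{4(1-\kappa)}{\bar r^4}>0 .
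	\end{align*}
	As $V=\alpha^{3/2}m^{-1/2}$, this means that $V_{rr}>0$ near $(\bar r,\pm\bar P)$.

	For $s$ slightly smaller than $2\bar r$, let $\nu(s)>0$ be the solution of~\eqref{eq s} with $P=\bar P$.
	It is of order $(2\bar r-s)^{1/2}$.
	So $a_1,a_2>0$ and $\bar P+\beta\nu(s)>0$, and
	\begin{align*}
		\Psi(s):=\psi(\bar P,\nu(s))=-\bar Ps^2+\frac{s(2\bar r-s)}{\bar r\,(\bar P+\beta\nu(s))}.
	\end{align*}
	If $\beta=0$, then $\Psi''$ is a negative constant.
	If $\beta\neq0$, the expansion of $\Psi$ in powers of $(2\bar r-s)^{1/2}$ has no term with exponent $1/2$ and a nonzero term with exponent~$3/2$, so that $|\Psi''|\to\infty$ as $s\to2\bar r$.
	In both cases $\Psi''$ has no zero on some interval ending at~$2\bar r$.
	We can therefore choose $b_1<b_2<\bar r$ close to $\bar r$ such that
	\begin{align*}
		D_\infty:=\Psi(2b_1)-2\Psi(b_1+b_2)+\Psi(2b_2)\neq0 .
	\end{align*}
	With $\iota=-\operatorname{sign}D_\infty$ and indices modulo four, we define
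	\begin{gather*}
		(\bar r_0,\bar r_1,\bar r_2,\bar r_3)=(b_1,b_1,b_2,b_2),\qquad \bar s_n=\bar r_n+\bar r_{n+1},\\
		(\bar P_n,\bar\nu_n)=\iota(-1)^n\bigl(\bar P,\nu(\bar s_n)\bigr).
	\end{gather*}
	The function $\psi$ is odd under $(P,\nu)\mapsto(-P,-\nu)$, and so
	\begin{align}\label{eq limit twist}
		\sum_{n=0}^3\psi(\bar P_n,\bar\nu_n)=\iota D_\infty<0 .
	\end{align}
	The function $V$ is even in~$P$, so the potential of the limit data is
	\begin{align}\label{eq limit potential}
		W_\infty(\xi)=\sum_{i=1}^2\bigl(V(b_i+\xi,\bar P)+V(b_i-\xi,\bar P)\bigr).
	\end{align}
	It satisfies $W_\infty'(0)=0$ and $W_\infty''(0)>0$.

	All inequalities used so far are open conditions on $(\bar P,b_1,b_2)$.
	Each $\Theta_k$ is analytic on the component of $\{a_1,a_2>0\}$ which contains the line $\nu=0$, and our four points lie in this component.
	It does not vanish identically there, because $\Theta_k(0,\nu)=2\pi(k_1-k_2)+4\nu+O(\nu^2)$.
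	So the union of the zero sets of all the $\Theta_k$ has measure zero.
	The maps $(\bar P,b_1,b_2)\mapsto(\bar P_n,\bar\nu_n)$ are submersions, and after a small change of our choices we may assume that
	\begin{align}\label{eq generic}
		\Theta_k(\bar P_n,\bar\nu_n)\neq0\qquad\text{for all $n$ and all $k$.}
	\end{align}

	\emph{Exact chains.}
	For each $n$ we choose a sequence of pairs $k$ as in lemma~\ref{lemma many revolutions} at the point $(\bar P_n,\bar\nu_n)$.
	All limits below are taken along these four sequences.
	The lemma gives functions $s_n(P)$, and the function $A$ formed from them as in~\eqref{eq A} converges in~$C^1$.
	Its limit takes the value $\bar s_0-\bar s_1+\bar s_2-\bar s_3=0$ at $\bar P_0$, and has the nonzero derivative~\eqref{eq limit twist} there.
	Hence $A$ has a zero $P_0\to\bar P_0$.
	Put $P_n=(-1)^nP_0$.
	For every $r_0$ near $b_1$, the recursion $r_{n+1}=s_n(P_n)-r_n$ then has period four.
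	As a function of $r_0-b_1$, the sum $\sum_nV(r_n,P_n)$ converges in $C^2$ to~$W_\infty$.
	So it has a nondegenerate minimum at some $r_0\to b_1$, which we choose.
	Now $r_n\to\bar r_n$, so that~\eqref{eq triangle} holds, and we obtain a closed concatenation of four non-planar solutions with $W'(0)=0$ and $W''(0)>0$.

	\emph{Early collisions.}
	Along one of these four solutions, of duration $T$, the planets might collide before the time~$T$.
	The first collision cannot be at the initial point.
	If it were, say at the time $T_0$, then the motion would be $T_0$-periodic, and $T$ modulo $T_0$ would be the time of an earlier collision at the opposite node.
	So the first collision is at the opposite node, and the state there is the same as at the time~$T$.
	We cut each solution off at its first collision.
	This gives a chain of nodal arcs with the same points $z_n$, the same numbers $\nu_n$ and the same potential, but possibly with smaller numbers of revolutions~$k'$.

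	These numbers satisfy $\Theta_{k'}(P_n,\nu_n)=0$, and $(P_n,\nu_n)\to(\bar P_n,\bar\nu_n)$.
	By~\eqref{eq generic} they still tend to infinity, and by~\eqref{eq large k} the ratio $k_2'/k_1'$ has the same limit as before.
	So lemma~\ref{lemma many revolutions} applies to them as well.
	It shows that the shortened arcs are eventually regular, and that the twist of the chain converges to the negative number~\eqref{eq limit twist}.

	\emph{Admissibility.}
	Consecutive numbers $\bar s_n$ are different, so eventually $|\nu_{n-1}|\neq|\nu_n|$ for all~$n$.
	At the $n$-th collision we have $w|\omega_n^-\cdot e_1|=|\nu_{n-1}|$ and $w|\omega_n^+\cdot e_1|=|\nu_n|$, whatever the signs of the two arcs are.
	Hence $\omega_n^+\neq\pm\omega_n^-$.
\end{proof}

\section{Proof of main theorem}\label{section main proof}

We can now state and prove the precise form of theorem~\ref{thm intro existence}.

\begin{theorem}\label{thm main}
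	Let $\alpha_1,\alpha_2>0$ with $\alpha_1+\alpha_2=1$, and let $0<c<1$.
	There are a closed non-planar chain of period four and a number $\mu_0>0$ such that the following holds for $0<\mu<\mu_0$.
	\begin{enumerate}[(i)]
		\item For every $\sigma\in\{\pm1\}^\ZZ$, the chain with signs $\sigma$ is shadowed by a collision-free solution $\gamma_{\mu,\sigma}$ with energy $-1/2$ and angular momentum~$ce_3$.
		\item If $\sigma$ is periodic, then so is $\gamma_{\mu,\sigma}$.
		\item The solutions $\gamma_{\mu,\sigma}$ and their rotations about $e_3$ fill a compact invariant set on which the flow has positive topological entropy.
	\end{enumerate}
	Moreover, given a neighbourhood of~$c$, for every sufficiently small $\mu$ there are infinitely many values of the angular momentum in this neighbourhood for which one of these solutions is periodic in the inertial frame.
\end{theorem}

\begin{proof}
	Parts (i) and~(ii) follow from lemma~\ref{lemma construction} and theorem~\ref{thm sufficient}~(iii).

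	The set in~(iii) consists of the rotations of the pieces of the solutions $\gamma_{\mu,\sigma}$ between the near collisions with numbers $0$ and~$4$.
	These pieces depend continuously on~$\sigma$, so the set is compact.
	Along the solutions, $|u|$ is small only near the encounters, and $\sigma_n$ is the sign of $u\cdot e_3$ at a small fixed time after the $n$-th encounter.
	So there are constants $\varrho,C>0$ such that two solutions which start at the encounter with number~$0$ and stay $\varrho$-close for the time $Cn$ have the same signs $\sigma_0,\dots,\sigma_{n-1}$.
	The entropy is therefore at least $(\log2)/C$.

	For the last claim we let the angular momentum vary in a small interval $[c_1,c_2]$ around~$c$, inside the given neighbourhood.
	In the proof of lemma~\ref{lemma construction}, the angular momentum enters only through the open condition~\eqref{eq triangle} and the function~$V$.
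	The function~\eqref{eq limit potential} has a nondegenerate minimum at $\xi=0$ for every $c\in[c_1,c_2]$.
	So the same numbers of revolutions give a chain for each of these values.
	It depends continuously on~$c$, and its radii are uniformly close to~$\bar r_n$.
	Put
	\begin{align*}
		\Omega(c)=c\sum_{n=0}^3\frac{1}{r_n^2\,w(z_n)^3}.
	\end{align*}
	For the limit data this function is strictly increasing, because $w$ decreases with $c$ by~\eqref{eq w}.
	Taking the numbers of revolutions large enough, we may thus assume that $\Omega(c_1)<\Omega(c_2)$.

	Let $\sigma$ be constant.
	The contraction in the proof of theorem~\ref{thm sufficient} is uniform in $c\in[c_1,c_2]$ and depends continuously on~$c$, and hence so does $\gamma_{\mu,\sigma}$.
	By~\eqref{eq angle step}, this solution is rotated after four arcs by the angle
	\begin{align*}
		4\pi-2\eps\,\Omega(c)+o(\eps).
	\end{align*}
	For small $\mu$ this is a continuous and nonconstant function of~$c$.
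	It is therefore a rational multiple of $\pi$ for infinitely many~$c$, and for these values the solution is periodic in the inertial frame.
\end{proof}

\begin{remark}
	The solutions are not close to planar ones.
	Along the arcs of lemma~\ref{lemma construction}, both semi-major axes are close to~$1$ and $\ell$ is close to~$\bar r$.
	So the eccentricities are close to $\sqrt{1-\bar r}$, and the mutual inclination $I$ is given by
	\begin{align*}
		c^2=\ell\,(\alpha_1^2+\alpha_2^2+2\alpha\cos I).
	\end{align*}
	By choosing $\bar r$ and~$c$, we can prescribe the eccentricity in $(0,1)$ and the inclination in $(0,\pi)$ with any accuracy, for every ratio of the masses.
\end{remark}

\begin{remark}
	The chain of lemma~\ref{lemma construction} belongs to a one-parameter family of closed admissible chains with the same integrals and the same period.
	Since $W''(0)>0$, theorem~\ref{thm necessary} shows that no other nearby member of the family is generating.
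	So in space the conservation laws at the collisions are not enough for a periodic chain to be continued.
\end{remark}

\end{document}
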